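\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Scalar Curvature Prevents Cinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a closed spin manifold, a lower bound on scalar curvature turns $L^{(n-1)/2}$ convergence of metric tensors into convergence of areas. Sets of bounded perimeter are precompact, perimeter $\Gamma$-converges, and the curvature bound holds in the limit. We assume no lower bound on the metric tensors and no isoperimetric, entropy or volume bound. The exponent is sharp for every $n\ge3$. These results follow from a continuation theorem for maps. If a map from such a manifold is almost an oriented isometric embedding on some measurable set, and its derivative is comparatively small in $L^1$ elsewhere, then that set covers almost the whole target.
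\end{abstract}

\maketitle

\section{Introduction}

Sequences of manifolds arising in stability problems for scalar curvature often come with integral estimates on their metric tensors, and one would like to deduce that the geometry converges. Allen and Sormani showed in \cite{AS} that $L^p$ convergence is not enough. Their basic obstruction is the cinched torus, where the tensors converge in every $L^p$ while a hypersurface is drawn tight. For warped products they removed this obstruction by assuming a $C^0$ bound from below. With Perales they later proved that such a bound, with volume convergence and a diameter bound, implies intrinsic flat convergence in general \cite{APS}. The bound from below is the hard hypothesis to verify, so it is natural to ask whether scalar curvature supplies it.

For distances it does not, as shown by Lee, Naber and Neumayer \cite{LNN} and by Kazaras and Xu \cite{KX1,KX2}. Positive results have therefore imposed a noncollapsing hypothesis, such as an entropy bound \cite{LNN}, a Cheeger or Poincar\'e bound \cite{ABK,HZ,BC}, or a Lipschitz bound \cite{MY1,MY2,Lee}. Others treat the near equality case of a particular rigidity theorem, as Dong and Song \cite{DS} and Wang and Zhang \cite{WZ} do for the positive mass theorem.

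In this paper we prove that scalar curvature does supply the bound from below for \emph{areas}, near an arbitrary limit metric and with no noncollapsing hypothesis. All metrics are smooth, $n\ge3$, and $\Per$ denotes perimeter.

\begin{thm}\label{main}
Let $M^n$ be a closed connected spin manifold. Assume that
\[
\Scal(g_j)\ge\kappa\qquad\text{and}\qquad g_j\to g\ \text{ in }L^{(n-1)/2}(M,g).
\]
\begin{enumerate}
\item[(a)] Any sets $E_j$ with $\Per_{g_j}(E_j)$ bounded have a subsequence converging in $L^1(M,g)$. If $E_j\to E$ then
\[
\Per_g(E)\le\liminf_{j\to\infty}\Per_{g_j}(E_j),
\]
and every $E$ of finite perimeter is a limit of smooth domains with $\Per_{g_j}(E_j)\to\Per_g(E)$.
\item[(b)] $\Scal(g)\ge\kappa$.
\end{enumerate}
\end{thm}

\begin{rmrk}
In dimension three this is $L^1$ convergence on any closed orientable manifold. If the volumes converge as well, then by (a) sets whose volumes tend to $V$ obey in the limit the sharp isoperimetric inequality of $g$ at volume $V$. So the isoperimetric information is here a conclusion.
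\end{rmrk}

Part (b) was proven for $C^0$ convergence by Gromov \cite{G1} and Bamler \cite{Bam}, and Gromov asked in \cite[Section 3.1.3]{G2} about convergence in measure. The closest earlier work is by Mazurowski and Yao \cite{MY2}, in dimension three. They show that convergence in measure does not preserve $\Scal\ge0$. They also show that it does under a uniform biLipschitz bound, or when $g_j$ and $g_j^{-1}$ converge in $L^p$ for large $p$ and the entropy is almost Euclidean. Lee \cite{Lee} treats all dimensions for biLipschitz constants near $1$. It is asked in \cite{MY2} whether convergence of $g_j$ and $g_j^{-1}$ in $L^p$, $p\ge1$, suffices by itself. For closed three-manifolds (b) answers this positively, without using $g_j^{-1}$.

In Example~\ref{ex-cinch} we see that (a) fails without the curvature bound, and in Example~\ref{ex-string} that areas cannot be replaced by distances. In Example~\ref{ex-rearr} we prove that both (a) and (b) fail for every exponent below $(n-1)/2$, even with positive scalar curvature and converging volumes.

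We deduce Theorem~\ref{main} from a theorem in which the topology may vary. Let $F$ be a smooth map between oriented Riemannian $n$-manifolds. A measurable set $G$ is an \emph{$\epsilon$-sheet} of $F$ if $F$ is injective on $G$ and, at each point of $G$, $dF$ preserves orientation and has singular values in $[(1+\epsilon)^{-1},1+\epsilon]$.

\begin{thm}\label{general}
Let $N^n$ be a closed connected oriented Riemannian manifold and let $M_j^n$ be closed spin manifolds with $\Scal\ge\kappa$. Let $F_j:M_j\to N$ be smooth maps with $\epsilon_j$-sheets $G_j$ of positive volume. Assume that $\epsilon_j\to0$ and
\begin{equation}\label{hyp}
\frac1{\Vol(G_j)}\int_{M_j\setminus G_j}|dF_j|\longrightarrow0 .
\end{equation}
Then $\Vol(G_j)\to\Vol(N)$ and $\Scal(N)\ge\kappa$. Moreover, (a) of Theorem~\ref{main} holds for sets $E_j\subset M_j$, where $E_j\to E$ means that $F_j(E_j\cap G_j)\to E$ in $L^1(N)$.
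\end{thm}

Here the sheets are merely measurable, they are allowed a priori to be arbitrarily small, and nothing is assumed about the degree. We end the paper with Theorem~\ref{euclid}, a scale invariant inequality for maps to $\R^n$.

The proof is global. A thin smooth cinch around a ball would make the rest of the manifold a fill-in with very large mean curvature, and these do not exist \cite{G2,Miao}. We have no smooth hypersurface to work with, so we use only the Lichnerowicz formula and the self-adjointness of the Dirac operator. There are two inductions, each starting at the infinitesimal scale of $M_j$ and doubling the radius. The first shows that there is no cinching wherever a spinor of bounded energy is nonzero. The second shows that such spinors exist at a definite scale.

Several ingredients are borrowed. Limits of Dirac operators were studied by Lott \cite{Lott}. Lemma~\ref{correct} is a spinor version of Buser's inequality as proven by Ledoux \cite{Led}. The degree argument in Proposition~\ref{double} is modeled on Colding's volume convergence \cite{Col} and Allard's integrality theorem \cite{All}. We use the Lipschitz truncation of Acerbi and Fusco \cite{AF} in the form given by Haj\l asz \cite{Haj}. The oscillator in Subsection~\ref{s-osc} is Witten's deformation \cite{Wit}, a Callias operator like those applied to scalar curvature in \cite{CZ}. We do not know whether the spin hypothesis can be removed.

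\section{Review}

In this section we fix our setting and collect the facts about Dirac operators that we need. Norms without a subscript are $L^2$ norms, and inner products are linear in the first variable.

\subsection{Sheets and Shadows}

Given a map $F$ with a sheet $G$, the \emph{shadow} $v^\flat$ of a function or one-form $v$ is its pushforward by $F|_G$, extended by zero off $F(G)$. ``Over $K$'' means on $F^{-1}(K)$.

\begin{defn}\label{conv}
Let $\Omega$ be an oriented Riemannian $n$-manifold. A sequence \emph{converging over} $\Omega$ consists of closed spin manifolds $M_j$ with $\Scal\ge-4k_j$, $0\le k_j\le1$, smooth proper maps $F_j$ from open subsets of $M_j$ to open sets exhausting $\Omega$, and $\epsilon_j$-sheets $G_j$. We require that $\epsilon_j\to0$ and that $\int_{F_j^{-1}(K)\setminus G_j}|dF_j|\to0$ for each compact $K$.
\end{defn}

We regard $h\in C_c^\infty(\Omega)$ as the function $h\circ F_j$ on $M_j$. Off $G_j$ its differential tends to zero in $L^1$. The volume over $K$ may be unbounded.

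\subsection{Dirac Operators}

See \cite{LM} for background. We tensor the spinor bundle with a fixed Hermitian space $V$ carrying anticommuting self-adjoint involutions $\gamma_0,\dots,\gamma_{n+1}$. Let $c$ be Clifford multiplication tensored with $\gamma_0$, and let $D=c\circ\nabla$. Then $\gamma_1,\dots,\gamma_{n+1}$ anticommute with $c$ and $D$, and $D^2=\nabla^*\nabla+\Scal/4$. If $\Scal\ge-4k$ and $T_t=(1+tD^2)^{-1}$ with $tk<1$, this formula and the maximum principle give
\begin{equation}\label{lich}
\|\nabla\Phi\|^2\le\|D\Phi\|^2+k\|\Phi\|^2,\qquad \|T_t\Phi\|_\infty\le(1-tk)^{-1}\|\Phi\|_\infty .
\end{equation}
The truncation $\Phi^m=\Phi\min(1,m/|\Phi|)$ satisfies $|\nabla\Phi^m|\le|\nabla\Phi|$. It differs from $\Phi$ on a set of volume at most $\|\Phi\|^2/m^2$. So for $k\le1$,
\begin{equation}\label{trunc}
|\ip{\Theta}{D(\Phi-\Phi^m)}|\le Cm^{-1}\|\Theta\|_\infty\|\Phi\|(\|\Phi\|+\|D\Phi\|).
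\end{equation}

\subsection{Limits of Dirac Operators}

Fix a sequence converging over $\Omega$. From now on all limits in $j$ are taken along a fixed nonprincipal ultrafilter, so that precompact sequences converge. Let $\HH$ be the Hilbert space of $L^2$ bounded sequences $[\Phi_j]$ of spinors, modulo those tending to zero. We use the same notation for one-forms.

Call $\Phi_j$ \emph{admissible} if $\|\Phi_j\|+\|D_j\Phi_j\|$ is bounded. By approximation we may take its terms to be Lipschitz. Let $\HH_0$ be the closure of the admissible classes, with orthogonal projection $P$.

\begin{lem}\label{limit}
The admissible classes form the domain of a self-adjoint operator on $\HH_0$, given by $D[\Phi_j]=P[D_j\Phi_j]$. Each $\Phi\in\Dom D$ has an \emph{optimal} representative, one with $[D_j\Phi_j]=D\Phi$. The operator induced by $T_t$ on $\HH$ is $(1+tD^2)^{-1}P$. Finally, if $\Theta,\Theta'\in\HH$ satisfy $\ip{\Theta}{[D_j\Phi_j]}=\ip{\Theta'}{[\Phi_j]}$ for all admissible $\Phi_j$, then $\Theta\in\Dom D$ and $D\Theta=P\Theta'$.
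\end{lem}

\begin{proof}
The operators induced by $(D_j\pm i)^{-1}$ are adjoint to each other, and the range of each is the set of admissible classes. So each has kernel $\HH_0^\perp$. Thus $D$ is well defined and symmetric, and $D\pm i$ map onto $\HH_0$. Applying $(D_j+i)^{-1}$ to a representative of $(D+i)\Phi$ gives an optimal representative. Composing the two resolvents gives the formula for $T_t$. For the last claim, take $\Phi_j=(D_j+i)^{-1}W_j$ with $[W_j]\perp\HH_0$ to see that $\Theta\in\HH_0$, and then use self-adjointness.
\end{proof}

We need two more projections. Let $\Pi$ project onto the closure of the uniformly bounded sequences. By Chebyshev's inequality $\Pi[\Phi_j]=\lim_{m\to\infty}[\Phi_j^m]$. Let $Q$ project onto the closure of those uniformly bounded sequences that are supported in $G_j$ over a fixed compact set.

Bounded functions on $\Omega$ act on $\ran Q$ by multiplication, and bounded one-forms act by Clifford multiplication. For $\Phi,\Phi'\in\HH$, the functional $h\mapsto\ip{hQ\Phi}{\Phi'}$ has a density in $L^1(\Omega)$. We denote it by $(\Phi,\Phi')$ and write $|\Phi|^2=(\Phi,\Phi)$. Thus $|\Phi|$ is a function on $\Omega$, while $|\Phi_j|$ is a function on $M_j$.

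\subsection{Key Lemma we apply to Correct Spinors}

Cutting off by a function on $\Omega$ creates errors that are small only in $L^1$. The following lemma removes them. It does not assume that $\|\Theta_j\|$ is bounded.

\begin{lem}\label{correct}
Let $\Theta_j$ be uniformly bounded Lipschitz spinors with $D_j\Theta_j=A_j+R_j$, where $\|A_j\|$ and $\|R_j\|_{L^1}$ are bounded. For $0<t<1/2$,
\[
\|\Theta_j-T_t\Theta_j\|^2+t\|D_jT_t\Theta_j\|^2\le C\sqrt t .
\]
If $\|R_j\|_{L^1}\to0$ and $A=[A_j]$, then $[D_jT_t\Theta_j]=T_t\Pi A$, and there is a \emph{correction} $\Theta'_j$ with
\[
\|\Theta_j'-\Theta_j\|\to0,\qquad \|\Theta'_j\|_\infty\le(1+o(1))\|\Theta_j\|_\infty,\qquad [D_j\Theta'_j]=P\Pi A .
\]
\end{lem}

\begin{proof}
For any $\Phi\in W^{1,2}(M_j)$, (\ref{trunc}) gives
\begin{equation}\label{weak}
|\ip{\Theta_j}{D_j\Phi}-\ip{A_j}{\Phi^m}|\le m\|R_j\|_{L^1}+Cm^{-1}\|\Phi\|(\|\Phi\|+\|D_j\Phi\|).
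\end{equation}
Take $\Phi=D_jT_t\Theta_j$. Then $Y=\ip{\Theta_j}{D_j\Phi}=\|\Phi\|^2+t\|D_j\Phi\|^2$, and $tY$ is the quantity to be estimated. We have
\[
Y\le\|A_j\|\sqrt Y+m\|R_j\|_{L^1}+CY/(m\sqrt t),
\]
and $m=2C/\sqrt t$ gives the first claim. Now suppose $\|R_j\|_{L^1}\to0$. Apply (\ref{weak}) to $\Phi=T_tW_j$ for any $[W_j]\in\HH$, and let $j\to\infty$ and then $m\to\infty$. This identifies $[D_jT_t\Theta_j]$. Since $T_t\to P$ strongly, we may take $\Theta_j'=T_{t_j}\Theta_j$ with $t_j\to0$ slowly.
\end{proof}

In particular, if $\Phi_j$ is admissible and uniformly bounded and $h\in C_c^\infty(\Omega)$, then $[h\Phi_j]\in\Dom D$ and
\begin{equation}\label{leib0}
D[h\Phi_j]=P\Pi\,[hD_j\Phi_j+1_{G_j}c(dh)\Phi_j].
\end{equation}
Truncations of admissible sequences are admissible. So $\Pi$ and $h\Pi$ preserve $\HH_0$, and hence commute with $P$.

\subsection{Allard's Compactness Lemma}

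The following is a form of the strong constancy lemma of \cite{All}.

\begin{lem}\label{allard}
Let $\NN_j$ be bounded in $L^1(\R^n)$ and supported in a fixed ball. Suppose $|\int\NN_j\,\partial_i\phi|\le C\|\phi\|_\infty+o(1)\|\nabla\phi\|_\infty$ for all $i$ and all $\phi\in C_c^1(\R^n)$. Then $\NN_j$ converges, both in measure and in distributions, to one and the same function.
\end{lem}

\begin{proof}
By Hahn--Banach, $\partial_i\NN_j=\alpha_i+\sum_l\partial_l\beta_{il}$ for measures supported in a fixed ball, with $\alpha_i$ bounded and $\beta_{il}\to0$ in total variation. So
\[
\NN_j=\sum\partial_i\Delta^{-1}\alpha_i+\sum\partial_i\partial_l\Delta^{-1}\beta_{il}.
\]
The first sum is precompact in $L^1_{loc}$. The second tends to zero in distributions, and in measure by the weak $(1,1)$ Calder\'on--Zygmund estimate.
\end{proof}

\section{Examples}

In this section we show that the hypotheses and conclusions of Theorem~\ref{main} cannot be improved in the obvious ways.

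\subsection{Cinched Tori}

\begin{ex}[\cite{AS}]\label{ex-cinch}
On the torus let $g_j=dr^2+f_j(r)^2g_{\mathbb T^{n-1}}$, where $f_j=1$ for $|r|\ge1/j$ and $f_j(0)=\frac12\le f_j\le1$. These converge to the flat metric in every $L^p$, $p<\infty$. The perimeter of $\{0<r<\pi\}$ jumps up in the limit, so Theorem~\ref{main}(a) fails without the curvature bound.
\end{ex}

\subsection{Drawstrings}

We use the following result of Kazaras and Xu \cite[Theorem 1.1]{KX2}. Its last inequality is read off from the explicit form of the metric in Section 2 of that paper.

\begin{thm}\label{KX}
Let $\Sigma$ be a closed oriented embedded submanifold of codimension two in an oriented manifold $(M^n,h)$, and let $A,\epsilon>0$. There is a metric $h'$, equal to $h$ outside the $\epsilon$-neighborhood of $\Sigma$, with
\[
\Scal(h')\ge\Scal(h)-\epsilon,\qquad h'|_{T\Sigma}=e^{-2A}h|_{T\Sigma},\qquad h'\le e^{2(n-2)A}h .
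\]
\end{thm}

\begin{ex}\label{ex-string}
Take $\Sigma$ connected, and let $A\to\infty$ and $\epsilon\to0$ much faster. The metrics $h'$ converge to $h$ in every $L^p$, $p<\infty$, with scalar curvature bounded below. Yet all distances between points of $\Sigma$ tend to zero.
\end{ex}

\subsection{Rearranged Manifolds}

Below the critical exponent, an $L^p$ limit remembers nothing but the volume.

\begin{ex}\label{ex-rearr}
Let $g$ and $h$ be metrics of equal volume on a closed connected oriented $M^n$. There are metrics $h_j$ and diffeomorphisms $\pi_j$ such that $\Scal(h_j)\ge\Scal(h)-1/j$ and
\[
h_j\to h\ \text{ in }L^q\text{ for all }q<\infty,\qquad g_j=\pi_j^*h_j\to g\ \text{ in }L^p\text{ for all }p<\tfrac{n-1}2 .
\]
\end{ex}

With $h$ round, every metric on $\mathbb S^n$ is such a limit of metrics of positive scalar curvature, so (b) fails. Now let $g$ be round, and let $h$ consist of two equal spheres joined by a thin neck of positive scalar curvature \cite{GL}. By the coarea formula, $g_j$ has hypersurfaces of small area that almost bisect the volume. The volume forms of $g_j$ converge in measure and their integrals converge, so they converge in $L^1$. Thus (a) fails as well.

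\begin{proof}
By diagonalization it suffices to fix $p\in[\frac12,\frac{n-1}2)$ and $\epsilon>0$ and make $\int|g_j-g|^p\le C\epsilon$.

Fill most of $(M,g)$ and most of $(M,h)$ with the same number of disjoint, oriented, almost Euclidean cubes of one small size. By the disk theorem \cite{Pal}, a diffeomorphism carries one family to the other. After pulling back $h$, we may assume that $|h-g|\le\epsilon$ off an open set $W$ with $\Vol_g(W)\le\epsilon$. It remains to make the $L^p$ norm of the metric small on $W$.

Choose disjoint closed coordinate balls in $W$ such that $\int|h|^p<\epsilon$ over the rest of $W$. In each ball $\{|x|\le1\}$ let $\pi_1(x)=x/|x|$. Choose a thin shell $1-w<|x|<1+w$, and cover most of the unit sphere by disjoint caps of radii less than $w$. Let $\chi(|x|)\in[0,1]$ be supported in the shell, with $\chi(1)=1$ and $|\chi'|\le2/w$. Over a cap of radius $s$, let $\pi_2$ replace the angular distance $\vartheta$ to its center by $(1-\chi)\vartheta+\chi s$, keeping the other polar coordinates fixed. Extend both maps by the identity and let $\pi=\pi_2\circ\pi_1$.

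We have $|d\pi_1|\le C/|x|$ and $|d\pi_2|\le Cs/\vartheta$. Since $2p<n-1$, the function $|d\pi|^{2p}$ is integrable. Let $W_0$ be the union of the cones over the caps inside the balls. If the shells are thin and the caps cover enough, then $\int_{W\setminus W_0}|\pi^*h|^p<2\epsilon$. The set $W_0$ is mapped into the union $\Sigma$ of the boundaries of the caps, which has codimension two. Almost every other point is mapped off $\Sigma$.

Apply Theorem~\ref{KX} to each component of $\Sigma$, with $A$ so large that $\int_{W_0}|\pi^*h'|^p<\epsilon$. With $A$ fixed, shrink the neighborhood. By dominated convergence $\int_W|\pi^*h'|^p<4\epsilon$, and $h'$ is as close to $h$ in $L^q$ as we like.

Finally, let $f_l$ be diffeomorphisms of $[0,1]$ that are linear near $0$ and the identity near $1$, with $f_l'(r)\le C/r$, and with $f_l\to1$, $f_l'\to0$ pointwise on $(0,1)$. Replace $\chi s$ by $\chi sf_l(\vartheta/s)$ in $\pi_2$, and then replace $\pi_1$ by $f_{l'}(|x|)x/|x|$ with $l'\gg l$. The result is a diffeomorphism, and by dominated convergence the bound persists.
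\end{proof}

\section{Proof of the Main Theorem}

The goal of this section is to prove Theorems~\ref{general} and~\ref{main}. In Proposition~\ref{double} we show that an almost parallel spinor propagates Euclidean behavior from one scale to the next. From this we deduce in Proposition~\ref{sobolev} that the lengths of admissible spinors converge to Sobolev functions. In Lemmas~\ref{cliff} and~\ref{osc} we use this to build a harmonic oscillator in the limit. The oscillator carries spinors to larger scales in Proposition~\ref{occupy}, and we then use these spinors to calibrate hypersurfaces.

\subsection{Regular Balls}

Consider a closed spin manifold with $\Scal\ge-4k$, a proper map $F$ from an open subset to an open subset of $\R^n$, and a sheet $G$. Define the measures
\[
\mathfrak e=F_*\big(1_{G^c}|dF|\,d\mathrm{vol}\big),\qquad \mu_\Phi=F_*\big((|\nabla\Phi|^2+k|\Phi|^2)\,d\mathrm{vol}\big).
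\]
Let $\theta=4^{-n-2}$, let $\eta>0$ be a small dimensional constant, and write $B_r=B(0,r)$.

\begin{defn}
A ball $B=B(y,r)$ is \emph{$\delta$-good} if $kr^2\le\delta$, $G$ is a $\delta$-sheet over $B$, and $\mathfrak e(B)\le\delta r^n$. It is \emph{regular} if the following holds after rescaling to $r=1$. We have $|B\setminus F(G)|\le\eta$, and for each Lipschitz $v:F^{-1}(B)\to[-1,1]$ with $\int|dv|^2\le1$ there is $u\in W^{1,2}(B)$ with
\[
\|u-v^\flat\|^2\le\eta,\qquad\|du\|^2\le\eta+\int|dv|^2 .
\]
\end{defn}

\begin{lem}\label{poinc}
If $G$ is a $\delta$-sheet with $\delta\ll\eta$, then all sufficiently small balls about almost every point of $F(G)$ are regular. If $B$ is a regular ball of radius $r$ and $v$ is Lipschitz, then off a subset of $B$ of measure $\theta|B|$ the function $v^\flat$ differs from its median by at most $C(r^{2-n}\int_{F^{-1}(B)}|dv|^2)^{1/2}$.
\end{lem}

\begin{proof}
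Near a density point of $G$ the map $F$ is an almost isometric diffeomorphism, and we take $u=v\circ F^{-1}$. For the second claim, subtract the median from $v$, divide by the stated bound, and truncate to $[-1,1]$. By regularity and the Euclidean Poincar\'e inequality, the shadow of the result is close to a constant in $L^2$ when $\eta$ is small and $C$ is large. That constant is near $0$ by the choice of median.
\end{proof}

\begin{prop}\label{double}
For $\eta$ small there are $\delta_1$ and $L\ge2$, depending only on $n$, such that the following holds. Suppose $B(y,Lr)$ is $\delta_1$-good and $B(y,r)$ is regular. Suppose there is a Lipschitz spinor $\Psi$ with $|\Psi|^\flat\ge1$ on half of $B(y,r)$ and $\mu_\Psi(B(y,Lr))\le\delta_1r^{n-2}$. Then $B(y,2r)$ is regular.
\end{prop}

\begin{proof}
Otherwise take counterexamples with $y=0$, $r=1$, $L=j$ and $\delta_1=j^{-2n}$. They converge over $\R^n$ with $k_j\to0$. We often omit the index $j$. By truncation we may assume $|\Psi|\le1$. Regularity of $B_1$ shows that $|\Psi|^\flat\ge3/4$ on $B_1$, off a set of measure $C\eta$. Let
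\[
\hat\Psi=\Psi/\max(|\Psi|,\tfrac14),\qquad\rho=\min\big(1,(4|\Psi|-1)_+\big),\qquad A^h=1_G\,\rho\,c(dh)\hat\Psi .
\]
Then $|\hat\Psi|=1$ where $\rho>0$. Over compact sets, $\nabla\hat\Psi$, $d\rho$ and $\sqrt k\,\hat\Psi$ tend to zero in $L^2$.

\emph{Step 1: functions with bounded gradient.} Fix $0\le h\in C_c^\infty(\R^n)$ and a small $t>0$. Let
\[
\Theta=h\rho\hat\Psi,\qquad\Xi=T_t\Theta,\qquad b=|\Xi|,\qquad\Phi=T_tA^h .
\]
By Lemma~\ref{correct} and (\ref{lich}) we have, in the limit,
\begin{equation}\label{b}
[D_j\Xi]=\Phi,\qquad\|b-h\rho\|^2\le C\sqrt t,\qquad\|db\|\le\|\Phi\|\le\|PA^h\| .
\end{equation}
Let $\varphi_\ell=\varphi(x/\ell)$, where $\varphi$ is a cutoff equal to $1$ near $0$. We claim that
\begin{equation}\label{db}
[db]=\lim_{\ell\to\infty}\big[\varphi_\ell\re\ip{\Phi}{c(\cdot)\hat\Psi}\big].
\end{equation}

The spinor $\Xi$ minimizes $I(\Xi')=t\|D_j\Xi'\|^2+\|\Xi'-\Theta\|^2$, so
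\[
I(\Xi')-I(\Xi)\ge t\|D_j(\Xi'-\Xi)\|^2 .
\]
For large $\ell$ we have $|\varphi_\ell b\hat\Psi-\Theta|\le|\Xi-\Theta|$ pointwise. Let $\Xi'$ be the correction of $\varphi_\ell b\hat\Psi$. Since $b=|\Xi-\Theta|$ on the support of $d\varphi_\ell$, we have $[D_j\Xi']=P\Pi W_\ell+O(1/\ell)$, where $W_\ell=[\varphi_\ell c(db)\hat\Psi]$. Hence
\[
\|P\Pi W_\ell-\Phi\|^2\le\|P\Pi W_\ell\|^2-\|\Phi\|^2+O(1/\ell),
\]
while $\|P\Pi W_\ell\|\le\|W_\ell\|\le\|db\|\le\|\Phi\|$. It follows that $W_\ell\to\Phi$ and $\|W_\ell\|\to\|db\|$. The latter means that $\varphi_\ell^2|\hat\Psi|^2db\to db$. Pairing $W_\ell$ with $\varphi_\ell c(\cdot)\hat\Psi$ now gives (\ref{db}).

\emph{Step 2: a change of variables formula.} By Kirszbraun's theorem and mollification, there is a smooth compactly supported $1$-Lipschitz map $(h^1,\dots,h^n):\R^n\to[0,\infty)^n$ with $h^i=x^i+4$ on $B_3$. Let $b^i$ and $\Phi^i$ be given by Step 1, and put $\mathbf b=(b^i-4)_i$. Let $\tilde\Psi$ be the correction of $\psi_0\hat\Psi$, where $\psi_0$ is a cutoff equal to $1$ on $B_3$. Define
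\[
X^i=\re\ip{\Phi^i}{c(\cdot)\tilde\Psi},\qquad Y^i=\re\ip{PA^{h^i}}{c(\cdot)\hat\Psi}.
\]
For fixed $t$ the one-forms $X^i$ are bounded in $W^{1,2}(M_j)$. By (\ref{lich}), $|\sum\xi_iX^i|\le(1+o(1))|\xi|$ pointwise. Over $B_3$ we have $X^i-db^i\to0$ in $L^2$ by (\ref{db}), and $[X^i]\to Y^i$ as $t\to0$.

Write $X^1\wedge\dots\wedge X^n=\det X\,d\mathrm{vol}$. Let $X_i^*$ be the vector field such that replacing $X^i$ by $\alpha$ in this product gives $\alpha(X_i^*)\,d\mathrm{vol}$. Note that $|X_i^*|\le C|X|$ and $|\det X|\le C|X|^2$.

Let $\zeta$ be a function of $|\Psi|$ that rises linearly from $0$ to $1$ on a subinterval of $[\frac12,\frac34]$. We let the length of this interval tend to zero slowly and choose its position by pigeonholing. Then over $B_3$ we have $\|d\zeta\|\to0$, and $\{0<\zeta<1\}$ has vanishing measure for $(1_G+|Y|^2)\,d\mathrm{vol}$.

Fix $1<s<2$ and a cutoff $\psi\in C_c^\infty(B_2)$ equal to $1$ on $B_s$. Let $v_j\ge0$ be uniformly bounded Lipschitz functions over $B_2$ with $\|dv_j\|$ bounded, and put $f=\psi\zeta v$. We claim that, uniformly for $\phi\in C_c^1(\R^n)$,
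\begin{equation}\label{piola}
\int f\,\partial_i\phi(\mathbf b)\det X+\int\phi(\mathbf b)\,df(X_i^*)=o(1)\|\phi\|_{C^1}.
\end{equation}
Apply Stokes' theorem to $f\phi(\mathbf b)$ times the product of the $X^l$, $l\ne i$, and replace $d\mathbf b$ by $X$. It remains to bound terms $\int f\phi(\mathbf b)\,dX^l\wedge\omega$, where $\omega$ is a product of $n-2\ge1$ of the forms $X$.

Let $\Theta'$ be the correction of $f\hat\Psi$, and let $\bar f=(|\Theta'|-\varepsilon_j)_+$ with $\varepsilon_j\to0$ slowly. Replacing $f$ by $\bar f$ costs $o(1)\|\phi\|_\infty$, because $dX^l$ is bounded in $L^2$ and $\omega$ in $L^2\cap L^\infty$. The new integral equals
\[
\pm\int(X^l-db^l)\wedge d\big(\bar f\phi(\mathbf b)\omega\big).
\]
The second factor has $L^2$ norm at most $C\|\phi\|_{C^1}$ and vanishes where $\bar f=0$. The first tends to zero in $L^2$ over $B_3$. Elsewhere $\{\bar f>0\}$ has vanishing volume, and by (\ref{db}) the first factor tends to zero there too. This proves (\ref{piola}).

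Now let $t=t_j\to0$ so slowly that (\ref{piola}) holds for each of the functions $1$, $v$ and $v^2$, and that $X-d\mathbf b\to0$ and $[X]=Y$ over $B_3$. By (\ref{b}), $\mathbf b-F\to0$ in $L^2$ on the part of $\{\zeta>0\}$ over $B_2$.

\emph{Step 3: the degree is an integer.} Let $H$ be the set over $B_2$ where $\zeta=1$, $|\mathbf b-F|\le\varepsilon_j$ and $|d\mathbf b-X|\le1$, again with $\varepsilon_j\to0$ slowly. Define
\[
\NN_j[v](z)=\sum_{p\in H,\ \mathbf b(p)=z}f(p)\operatorname{sign}\det d\mathbf b(p).
\]
By the area formula, $\int\NN_j[v]\phi=\int f\phi(\mathbf b)\det X+o(1)\|\phi\|_\infty$. By (\ref{piola}) and Lemma~\ref{allard}, $\NN_j[v]$ converges in measure to a function $\NN[v]$ with
\[
\int\NN[v]\phi=\lim\int f\phi(F)\det X .
\]
If $v=1$ and $\phi$ is supported in $B_s$, the second integral in (\ref{piola}) tends to zero. So $\NN[1]$ is a constant $d$ on $B_s$. Since $\NN_j[1]$ is integer valued on $B_{s-\varepsilon_j}$, $d$ is an integer.

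\emph{Step 4: the degree is one.} Let $\chi\in C_c^\infty(B_s)$. As $X$ is a contraction up to $o(1)$, we have $|\det X|\le\frac{1+o(1)}n\sum|X^i|^2$. As $\chi\Pi$ commutes with $P$,
\begin{equation}\label{chain}
d\int\chi^2\le\frac1n\sum_i\|\chi Y^i\|^2\le\frac1n\sum_i\|P\chi A^{h^i}\|^2\le\lim\int\chi^2(\rho^\flat)^2\le\int\chi^2 .
\end{equation}
For a lower bound, fix $0\le\bar h\in C_c^\infty(B_1)$ equal to $x^i+1$ on $B_{1/2}$. Apply the regularity of $B_1$ to a dimensional multiple of the function $b$ obtained from $\bar h$ in Step 1, with $t$ small. By (\ref{b}) we get $u$ with $\|u-\bar h\|^2\le C\eta$ and $\|du\|^2\le\|PA^{\bar h}\|^2+C\eta$. On the other hand,
\[
\|du\|^2\ge\|d\bar h\|^2-2\|u-\bar h\|\|\Delta\bar h\|\ge\|A^{\bar h}\|^2-C\sqrt\eta .
\]
So $\|(1-P)A^{\bar h}\|^2\le C\sqrt\eta$. For $\chi$ supported in $B_{1/2}$ we have $\chi PA^{h^i}=\chi PA^{\bar h}$. Thus $Y^i$ is within $C\eta^{1/4}$ of $1_G\rho\,dx^i$ in $L^2$ over $B_{1/2}$, and $d\ge1-C\eta^{1/4}>0$.

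Hence $d=1$, and equality holds throughout (\ref{chain}). Therefore $Y^i=[1_Gdx^i]$ over compact subsets of $B_s$, and $\zeta^\flat\to1$ in measure on $B_s$. In particular $|B_s\setminus F(G)|\to0$.

\emph{Step 5: conclusion.} On $B_s$, the functions $\NN[v]$ and $\NN[v^2]$ are now the weak limits of $v^\flat$ and $(v^\flat)^2$. Discarding the points of $H$ with $\det d\mathbf b\le0$ changes $\NN_j$ by $o(1)$ in $L^1_{loc}(B_s)$. Since $\NN_j[1]\to1$ in measure, most points then have exactly one preimage. At such points $\NN_j[v^2]=\NN_j[v]^2$. Thus $\NN[v^2]=\NN[v]^2$, and $v^\flat$ converges strongly to $u=\NN[v]$.

For vector fields $Z$ supported in $B_s$, (\ref{piola}) gives $|\int u\dv Z|\le\|Z\|\lim\|dv_j\|$. Since $s<2$ was arbitrary, $v_j^\flat\to u$ in $L^2(B_2)$ and $\|du\|\le\lim\|dv_j\|$. Applied to $1$ plus a sequence violating the regularity of $B_2$, this is a contradiction.
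\end{proof}

\subsection{Convergence of the Lengths of Spinors}

We now iterate Proposition~\ref{double}. No hypothesis of regularity remains in the result.

\begin{lem}\label{hajl}
There are dimensional constants $\delta_2$, $L'$ and $C$ with the following property. Let $\Phi$ be a Lipschitz spinor and let $z,z'$ be Lebesgue points of $v=|\Phi|^\flat$. Suppose each ball $B$ about $z$ or $z'$ of radius $r\le2L'|z-z'|$ is $\delta_2$-good and has $\mu_\Phi(B)\le\Lambda^2r^n$. Then $|v(z)-v(z')|\le C\Lambda|z-z'|$.
\end{lem}

\begin{proof}
Let $L'=2L+1$ and $B=B(z,s)$, with $s\le2|z-z'|$. Choose $\delta_2\ll\delta_1$. By the maximal inequality, the following holds for all $y\in B$ off a set of measure $\theta|B|$: every ball $B(y,r)$ with $r\le2Ls$ is $\delta_1$-good and has $\mu_\Phi\le C\Lambda^2r^n$. Discarding a null set, we may assume that the first claim of Lemma~\ref{poinc} applies to $y$ if $v(y)>0$, and that $y$ is a Lebesgue point of $v$.

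Suppose one such $y$ has $v(y)\ge C_1s\Lambda$, where $C_1$ is large. We show by induction that the balls $B(y,2^{1-i}s)$, $i\ge0$, are regular, starting from the small ones. If they are regular up to radius $r\le s$, then Lemma~\ref{poinc} bounds the differences of consecutive medians. Summing, the median of $v$ on $B(y,r)$ is within $Cr\Lambda$ of $v(y)$, so it is at least $v(y)/2$. Proposition~\ref{double} then applies to $2\Phi/v(y)$ and completes the induction. Thus $B(y,2s)\supset B$ is regular.

If there is no such $y$, then $v\le C_1s\Lambda$ on $B$ off a set of measure $\theta|B|$. In both cases there is a constant $c_B$ with $|v-c_B|\le Cs\Lambda$ on $B$, off a set of measure $2^n\theta|B|$. The same holds at $z'$. By the choice of $\theta$, if one of these balls contains another of half the radius, their constants differ by at most $Cs\Lambda$. Summing over dyadic radii at $z$ and $z'$ proves the lemma.
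\end{proof}

\begin{prop}\label{sobolev}
Let $\Phi=[\Phi_j]$ be admissible for a sequence converging over $\Omega$. Then $|\Phi_j|^\flat\to|\Phi|$ in $L^1_{loc}$, and $(d|\Phi_j|)^\flat\rightharpoonup d|\Phi|$ weakly in $L^2$. In particular $\|d|\Phi|\|\le\lim\|\nabla\Phi_j\|$.
\end{prop}

\begin{proof}
Work on a compact set $K$ in a small normal chart, and write $v_j=|\Phi_j|^\flat$. By the maximal inequality and Lemma~\ref{hajl}, $v_j$ is bounded by $\Lambda$ and $C\Lambda$-Lipschitz off a subset of $K$ of measure $C\Lambda^{-2}+o(1)$. Extend it from there to a function $u_j$ with the same bounds. We have $du_j=(d|\Phi_j|)^\flat$ almost everywhere off the exceptional set. By Cauchy--Schwarz,
\[
\|v_j-u_j\|_{L^1(K)}+\|(d|\Phi_j|)^\flat-du_j\|_{L^1(K)}\le C/\Lambda+o(1).
\]
The $u_j$ converge uniformly and $\Lambda$ is arbitrary, so both convergences follow. The limit of $v_j$ is $|\Phi|$, as one sees by truncation.
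\end{proof}

By polarization, if $\Phi_j$ and $\Phi_j'$ are admissible and uniformly bounded, the shadows of $\ip{\Phi_j}{\Phi'_j}$ and of its differential converge in the same way to $(\Phi,\Phi')$ and its differential.

\subsection{Clifford Multiplication in the Limit}

Next we show that the part of $M_j$ off the sheet decouples, and that $D$ behaves like a Dirac operator on $\Omega$.

\begin{lem}\label{cliff}
For $h\in C_c^\infty(\Omega)$, the operator $hQ$ preserves $\Dom D$, and
\begin{equation}\label{leib}
D(hQ\Phi)=hQD\Phi+c(dh)Q\Phi .
\end{equation}
If $\Phi\in\Dom D$ has a uniformly bounded representative and $\alpha$ is a smooth compactly supported one-form, then $c(\alpha)Q\Phi\in\Dom D$.
\end{lem}

\begin{proof}
Let $\Phi_j$ be admissible and uniformly bounded, and let $h$ be real. Write $S=c(dh)Q$, $\nabla_h\Phi=[1_G\nabla_{\nabla h}\Phi_j]$ and $E=\int|dh|^2|\Phi|^2$. For $\nu\in\R$, let $\Theta'$ be the correction of $\Theta=e^{i\nu h}\Phi_j$. Then
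\[
\|[D_j\Theta']\|^2\le\|[D_j\Phi_j]\|^2+2\nu\re\ip{[D_j\Phi_j]}{iS\Phi}+\nu^2E .
\]
Apply Proposition~\ref{sobolev} to $\ip{\Theta'}{\Phi_j}$, whose limit is $e^{i\nu h}|\Phi|^2$. The product rule gives $\ip{\nabla_h\Theta'}{\Theta}=i\nu E+\ip{\nabla_h\Phi}{\Phi}$. Testing $\nabla\Theta'$ against $i\nu1_G\,dh\otimes\Theta$, we get
\[
\lim\|\nabla\Theta'\|^2\ge\nu^2E+2\nu\re\ip{\nabla_h\Phi}{i\Phi}.
\]
By (\ref{lich}), the difference of the two right hand sides is bounded below independently of $\nu$. So its linear term vanishes:
\[
\operatorname{Im}\ip{[D_j\Phi_j]}{S\Phi}=\operatorname{Im}\ip{\nabla_h\Phi}{\Phi}.
\]
Proposition~\ref{sobolev} also gives $\ip{\nabla_h\Phi}{\Phi'}+\ip{\Phi}{\nabla_h\Phi'}=-\int\Delta h\,(\Phi,\Phi')$. Polarizing the first identity and inserting the second,
\[
\ip{S\Phi}{[D_j\Phi'_j]}=-\ip{S[D_j\Phi_j]+2Q\nabla_h\Phi+\Delta h\,Q\Phi}{\Phi'}
\]
for uniformly bounded admissible $\Phi'_j$. By (\ref{trunc}) this extends to all admissible $\Phi'_j$. By Lemma~\ref{limit}, $S\Phi\in\Dom D$ and $DS\Phi\in P\ran Q$. Truncation shows that $S\Phi$ again has a uniformly bounded admissible representative.

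The anticommutator of two such operators is $-2\ip{dh}{dh'}Q$. Every test function is a finite sum of functions $\ip{dh}{dh'}$. Indeed, for a local coordinate $x$,
\[
\psi|dx|^2=\ip{d(\psi x)}{dx}-\ip{d\psi}{d(x^2/2)}.
\]
So $hQ\Phi\in\Dom D$ and $D(hQ\Phi)\in P\ran Q$. By truncation $hQ$ preserves $\HH_0$. Hence $hQ$ and $Q$ commute with $P$, and $D(hQ\Phi)\in\ran Q$.

Now $W=[h\Phi_j]-hQ\Phi$ lies in $\Dom D$ and $QW=0$. For $h'$ and $\Phi'$ as above, $\ip{DW}{h'Q\Phi'}=\ip{W}{D(h'Q\Phi')}=0$. So $QDW=0$, and (\ref{leib}) follows from (\ref{leib0}). For general $\Phi\in\Dom D$, we have $QD[\Phi_j^m]\rightharpoonup QD\Phi$ by (\ref{trunc}), and the graph of $D$ is weakly closed. The last claim follows by writing $\alpha$ as a finite sum of forms $h\,dh'$.
\end{proof}

\subsection{A Harmonic Oscillator}\label{s-osc}

Consider a sequence converging over $\Omega$ with $\Scal\ge\kappa\ge-4$. Let $B(y,4r_0)$ be a relatively compact normal ball with oriented normal coordinates $x^i$. Let $r=|x|$, and let $e^i$ be the radially parallel coframe. We take $r_0$ so small that $\sum|dx^i-e^i|\le\frac14$ and $\Delta(r^2/2)\ge n-\frac14$ on this ball.

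Fix radial cutoffs $\varphi$ and $\chi$. The first equals $1$ on $B(y,2r_0)$ and is supported in $B(y,3r_0)$. The second equals $1$ on $B(y,r_0)$ and is supported in $B(y,2r_0)$. Define a self-adjoint operator on $\HH_0$ by
\[
\BB=D+\lambda\Big(\sum_{i=1}^n\varphi x^i\gamma_iQ+r_0(1-\varphi Q)\gamma_{n+1}\Big),
\]
and let $\beta(y,\lambda)$ be the distance from $0$ to its spectrum. It depends continuously on $\lambda$, on $y$ and on the frame at $y$.

Let $\Theta\in\Dom D\cap\ran Q$ be such that $v=|\Theta|$ has compact support in $B(y,2r_0)$. Apply the Lichnerowicz formula to an optimal representative, and use Proposition~\ref{sobolev} and (\ref{leib}). For every smooth vector field $Z$ we obtain
\begin{multline}\label{bochner}
\|\BB\Theta\|^2\ge\int|\nabla v+vZ|^2+\int\Big(\frac\kappa4+\dv Z-|Z|^2+\lambda^2r^2\Big)v^2\\
+\lambda\sum_i\ip{c(dx^i)\gamma_i\Theta}{\Theta}.
\end{multline}

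\begin{lem}\label{osc}
There are $\lambda_0$ and $C$, depending only on $n$, $r_0$ and bounds for the geometry of the ball, such that the following hold for $\lambda\ge\lambda_0$.
\begin{enumerate}
\item[(i)] If $\|\Phi\|=1$ and $\|\BB\Phi\|\le\sqrt\lambda$, then $\|D\Phi\|^2\le C\lambda$ and
\[
\|\Phi-\chi Q\Phi\|^2+\int_{B(y,2r_0)}r^2|\Phi|^2\le C/\lambda .
\]
\item[(ii)] Either $\beta\le C/\sqrt\lambda$ or $\beta>\sqrt\lambda/10$, and these ranges are disjoint.
\item[(iii)] Suppose some $\Phi\in\Dom D$ has $|\Phi|>0$ on a set of positive measure. Then that set contains a point $y$ such that, for each permissible $r_0$ and all $\lambda\ge\lambda_0$, we have $\beta(y,\lambda)\le C/\sqrt\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{leib}), the anticommutator of $D$ with the potential has norm at most $C\lambda$. Expanding $\|\BB\Phi\|^2$ gives (i).

For (ii), note that $\sigma_i=c(e^i)\gamma_i$ are commuting self-adjoint involutions. Since $F_j$ preserves orientation on $G_j$, the operator $\tau=\prod(-\sigma_i)$ is induced by the analogous parallel involution on $M_j$. That involution anticommutes with $D_j$ and with $\gamma_1,\dots,\gamma_n$. So $\tau$ anticommutes with $\BB$ on the spinors $\Theta$ in (\ref{bochner}). If $\tau\Theta=-\Theta$, then $\sum\sigma_i\ge-(n-2)$ on $\Theta$. Taking $Z=\lambda r\nabla r$ in (\ref{bochner}) gives
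\begin{equation}\label{gap}
\|\BB\Theta\|^2\ge(\tfrac32\lambda-1)\|\Theta\|^2\ge\lambda\|\Theta\|^2\qquad\text{if }\tau\Theta=-\Theta .
\end{equation}

Suppose $\beta\le\sqrt\lambda/10$. Choose a unit $\Phi$ with $\|(\BB-\mu)\Phi\|\le\lambda^{-1/2}$, where $\mu=\pm\beta$. Split $\chi Q\Phi=\Theta_++\Theta_-$ into eigenvectors of $\tau$. By (i) and (\ref{leib}),
\[
\BB\Theta_\pm=\mu\Theta_\mp+O(\lambda^{-1/2}).
\]
By (\ref{gap}), $\|\Theta_-\|\le\frac1{10}+O(1/\lambda)$, and so $\|\Theta_+\|\ge\frac12$. The symmetry of $\BB$ gives $\mu(\|\Theta_+\|^2-\|\Theta_-\|^2)=O(\lambda^{-1/2})$. This proves (ii).

For (iii), truncate $\Phi$ and cut it off to a small ball with a smooth oriented orthonormal coframe, which defines operators $\sigma_i$ as above. By Lemma~\ref{cliff}, its components in the joint eigenspaces of the $\sigma_i$ lie in $\Dom D$. The operator $\gamma_i$ reverses $\sigma_i$ and preserves the others. So we find $\Phi_0\in\Dom D\cap\ran Q$ with $\sigma_i\Phi_0=-\Phi_0$ for all $i$, and with $|\Phi_0|>0$ on a positive part of the given set. Let $y$ be a point of this part which is a Lebesgue point of $|\Phi_0|^2$ and $|D\Phi_0|^2$, and use this coframe at $y$.

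Let $u=\chi e^{-\lambda r^2/2}$. Since $(\gamma_i-c(e^i))\Phi_0=\gamma_i(1+\sigma_i)\Phi_0=0$, we have
\[
|\BB(u\Phi_0)|\le u|D\Phi_0|+C\lambda r^2u|\Phi_0|+Ce^{-\lambda r_0^2/2}|\Phi_0| .
\]
Thus $\|\BB(u\Phi_0)\|/\|u\Phi_0\|$ stays bounded as $\lambda\to\infty$. So the first alternative in (ii) holds for large $\lambda$, and by continuity it holds for all $\lambda\ge\lambda_0$.
\end{proof}

\subsection{Existence of Spinors at a Definite Scale}

So far we have not excluded that $|\Phi|=0$ for every $\Phi\in\Dom D$. This is the purpose of the second induction. Given a constant $K$, call $B(y,r)\subset\R^n$ \emph{occupied} if there is a spinor with
\[
r^{-n}\|\Phi\|^2+r^{2-n}\|D\Phi\|^2\le K,\qquad\big|\{|\Phi|^\flat\ge1\}\cap B(y,r)\big|\ge r^n/K .
\]

\begin{prop}\label{occupy}
There are dimensional constants $K$ and $\delta_3$ such that the following holds for almost every $y\in F(G)$. If $B(y,r)$ is $\delta_3$-good for all $r\le8s$, then $B(y,s)$ is occupied.
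\end{prop}

\begin{proof}
For $K$ large, bump functions show that all small balls about the image of a density point of $G$ are occupied. So it suffices to prove that $B_2$ is occupied whenever $B_1$ is occupied and $B_8$ is $\delta_3$-good.

If not, take counterexamples with $\delta_3\to0$. They converge over $B_8$. By Proposition~\ref{sobolev}, some $\Phi\in\Dom D$ has $|\Phi|>0$ on a subset of $B_1$ of positive measure. Apply Lemma~\ref{osc} with $r_0=1$ and a large dimensional constant $\lambda$. We obtain a unit $\Phi'\in\Dom D$ with $\|D\Phi'\|\le C$ and $\int_{B_2}|\Phi'|^2\ge\frac12$.

By Proposition~\ref{sobolev} and the Sobolev inequality, $|\Phi'|>c$ on a subset of $B_2$ of measure greater than $c$. The constants $c$ and $C$ are dimensional and \emph{do not depend on $K$}. So if $K$ was chosen large enough, an optimal representative of $\Phi'/c$ shows that $B_2$ is occupied. This is a contradiction.
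\end{proof}

\subsection{Proof of Theorems \ref{general} and \ref{main}}

\begin{proof}[Proof of Theorem~\ref{general}]
Rescale so that $\kappa\ge-4$. The sequence converges over $N$. Since the ultrafilter is arbitrary, it suffices to prove each assertion along it.

Cover $N$ by finitely many small normal charts, and fix a small $s>0$. The set of centers of balls of radius at most $8s$ that are not $\delta_3$-good has measure at most $C\int_{M_j\setminus G_j}|dF_j|$, by the maximal inequality. By (\ref{hyp}) this is less than the measure of $F_j(G_j)$. So by Proposition~\ref{occupy} some ball of radius $s$ is occupied for each large $j$, and Lemma~\ref{osc}(iii) applies. The oriented frame bundle of $N$ is connected. So by Lemma~\ref{osc}(ii), for every small $r_0$,
\begin{equation}\label{all}
\beta(y,\lambda)\le C/\sqrt\lambda\qquad\text{for all }y\in N\text{ and }\lambda\ge\lambda_0 .
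\end{equation}
By Lemma~\ref{osc}(i) there are thus spinors $\Theta=\Theta_{y,\lambda}$ as in (\ref{bochner}) with
\[
\|\Theta\|=1,\qquad\|\BB\Theta\|^2\le C/\lambda,\qquad\int r^2|\Theta|^2\le C/\lambda .
\]

\emph{The scalar curvature.} Let $|dx|_1$ be the sum of the singular values of the coordinate map. The singular value decomposition gives $\sum c(dx^i)\gamma_i\ge-|dx|_1$. In normal coordinates,
\[
|dx|_1=n+\tfrac16\Ric(x,x)+O(r^3),\qquad\Delta(r^2/2)=n-\tfrac13\Ric(x,x)+O(r^3).
\]
Fix $\varepsilon>0$ and take $Z=\nabla\big(\lambda r^2/2-\frac18\Ric(x,x)-\varepsilon r^2\big)$. Then
\[
\dv Z-|Z|^2+\lambda^2r^2-\lambda|dx|_1=-\tfrac14\Scal(y)-2n\varepsilon+4\varepsilon\lambda r^2+O(r+\lambda r^3).
\]
For $r_0$ small, independently of $\lambda$, (\ref{bochner}) gives $C/\lambda\ge\frac14(\kappa-\Scal(y))-3n\varepsilon$. Letting $\lambda\to\infty$ and then $\varepsilon\to0$, we get $\Scal(y)\ge\kappa$.

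\emph{A spinor of almost constant length.} Fix $r_0$ and take $Z=\lambda r\nabla r$. With $v=|\Theta_{y,\lambda}|$, the same expansions give $\|\nabla v+vZ\|^2\le C$. Let $s=C'/\sqrt\lambda$, with $C'$ so large that $B(y,s)$ carries half of $v^2$. On this ball $e^{\lambda r^2/2}v$ has $L^2$ norm comparable to $1$, and its gradient is bounded in $L^2$. Divide it by its mean. By the Poincar\'e inequality the resulting function $a_y$ satisfies, for $\lambda$ large,
\[
\int_{B(y,s)}|da_y|^2\le Cs^n,\qquad\int_{B(y,s)}|a_y-1|^2\le Cs^{n+2}.
\]

Cover $N$ by balls $B(y_i,s)$, $i\le l$, with bounded overlap. Choose $\psi_i$ supported in them with $\sum\psi_i^2=1$ and $|d\psi_i|\le C/s$. By Lemma~\ref{cliff} there are elements of $\Dom D\cap\ran Q$ with lengths $\psi_ia_{y_i}$. Regard them together as one spinor $\Phi$, with $V$ replaced by $V^l$. All our results apply to this bundle.

We have $\||\Phi|-1\|\le Cs$, so $U=\{|\Phi|<\frac12\}$ has measure at most $Cs^2$. On $U$ we have $|d|\Phi|^2|\le\sum(a_{y_i}|d\psi_i|+\psi_i|da_{y_i}|)$, and the integral of this over $U$ is at most $Cs$. Replace $\Phi$ by the truncation of $2\Phi$ at height $1$. Then $w=|\Phi|^2$ satisfies
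\begin{equation}\label{w}
0\le w\le1,\qquad\|1-w\|_{W^{1,1}(N)}\le Cs .
\end{equation}

\emph{The volume.} The shadows $|\Phi_j|^\flat$ vanish off $F_j(G_j)$ and converge to $\sqrt w$. Since $s$ is arbitrary, $\Vol(N\setminus F_j(G_j))\to0$. Thus $\Vol(G_j)\to\Vol(N)$.

\emph{Compactness.} Let $E_j\subset M_j$ have bounded perimeter. Choose smooth $u_j:M_j\to[0,1]$ within $1/j$ of $1_{E_j}$ in $L^1$, with $\int|du_j|\le\Per(E_j)+1/j$. By the first part of Lemma~\ref{correct}, $u_j\Phi_j$ is within $Ct^{1/4}$ in $L^2$ of the admissible sequence $T_t(u_j\Phi_j)$. By Proposition~\ref{sobolev}, $u_j^\flat|\Phi_j|^\flat$ therefore converges in $L^1$. By (\ref{w}), with $s$ arbitrary, $u_j^\flat$ converges in $L^1$. Its limit is the indicator of a set $E$.

\emph{Lower semicontinuity.} Let $Z$ be a smooth vector field on $N$ with $|Z|\le1$. By Lemma~\ref{cliff}, $\Phi'=c(Z)\Phi$ lies in $\Dom D$, and $\Phi,\Phi',D\Phi,D\Phi'$ all lie in $\ran Q$. Truncating and correcting, we choose optimal representatives of $\Phi$ and $\Phi'$ bounded by $1+o(1)$. For any smooth $u_j$,
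\[
\re\ip{c(du_j)\Phi_j}{\Phi'_j}=\re\ip{u_j\Phi_j}{D_j\Phi'_j}-\re\ip{u_jD_j\Phi_j}{\Phi'_j}.
\]
If the $u_j$ are uniformly bounded and $u_j^\flat\to u$ in $L^1$, the right side tends to $\int uq$, where $q=\re\big((\Phi,D\Phi')-(D\Phi,\Phi')\big)$. Taking $u_j=h\circ F_j$ shows that $q=-\dv(wZ)$. Taking the $u_j$ chosen above gives
\[
\Big|\int_E\dv(wZ)\Big|\le\lim\int|du_j|\le\lim\Per(E_j).
\]
Let $s\to0$ using (\ref{w}), and take the supremum over $Z$. We get $\Per(E)\le\lim\Per(E_j)$.

\emph{Attainment.} Given $E$ of finite perimeter, choose smooth $h:N\to[0,1]$ close to $1_E$ in $L^1$, with $\int|dh|$ close to $\Per(E)$. We have $\int|d(h\circ F_j)|\to\int|dh|$. The coarea formula, Sard's theorem and diagonalization give the required domains as superlevel sets of these functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F_j:(M,g_j)\to(M,g)$ be the identity. Let $G_j=\{|g_j-g|\le\epsilon_j\}$, where $\epsilon_j\to0$ so slowly that $\Vol_g(M\setminus G_j)\to0$. Let $\lambda_1^2\ge\dots\ge\lambda_n^2$ be the eigenvalues of $g_j$ with respect to $g$. Then
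\[
|dF_j|\,d\mathrm{vol}_{g_j}\le C\lambda_1\cdots\lambda_{n-1}\,d\mathrm{vol}_g\le C|g_j|^{(n-1)/2}\,d\mathrm{vol}_g .
\]
The right side is uniformly integrable. So (\ref{hyp}) holds, and Theorem~\ref{general} applies.
\end{proof}

\section{Maps to Euclidean Space}

When the scalar curvature is nonnegative and the target is $\R^n$, the induction in Proposition~\ref{occupy} never stops. This gives an inequality with dimensional constants.

\begin{thm}\label{euclid}
There are $\epsilon_n,C_n>0$ such that the following holds. Let $M^n$ be a closed spin manifold with $\Scal\ge0$, and let $G$ be an $\epsilon_n$-sheet of a smooth map $F:M\to\R^n$. Then
\[
\Vol(G)\le C_n\int_{M\setminus G}|dF| .
\]
\end{thm}

\begin{proof}
Take $\epsilon_n=\delta_3$ and $k=0$. Suppose the inequality fails with $C_n$ large. By the maximal inequality, there is a subset of $F(G)$ of positive measure about whose points all balls are $\delta_3$-good. By Proposition~\ref{occupy}, all balls about one of these points are occupied. Then $|F(G)|\ge r^n/K$ for every $r$, which is impossible since $M$ is compact.
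\end{proof}

No such inequality holds without the curvature hypothesis. To see this, let $G$ be a flat ball and close it off by a thin cinched collar ending in a tiny cap. Let $F$ be the identity on $G$, fixed in the angular variable along the collar, and a cone map on the cap. The integral on the right tends to zero as the collar and the cap shrink.

\begin{thebibliography}{APS}

\bibitem[AF]{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. 86 (1984).

\bibitem[All]{All} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. 44 (1986).

\bibitem[ABK]{ABK} B. Allen, E. Bryden and D. Kazaras, \emph{On the stability of Llarull's theorem in dimension three}, arXiv:2305.18567.

\bibitem[APS]{APS} B. Allen, R. Perales and C. Sormani, \emph{Volume above distance below}, J. Differential Geom. 126 (2024).

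\bibitem[AS]{AS} B. Allen and C. Sormani, \emph{Contrasting various notions of convergence in geometric analysis}, Pacific J. Math. 303 (2019).

\bibitem[Bam]{Bam} R. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. 23 (2016).

\bibitem[BC]{BC} E. Bryden and L. Chen, \emph{Stability for a class of three-tori with small negative scalar curvature}, arXiv:2404.12795.

\bibitem[CZ]{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).

\bibitem[Col]{Col} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem[DS]{DS} C. Dong and A. Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. 239 (2025).

\bibitem[G1]{G1} M. Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. 12 (2014).

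\bibitem[G2]{G2} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980).

\bibitem[Haj]{Haj} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem[HZ]{HZ} S. Hirsch and Y. Zhang, \emph{Stability of Llarull's theorem in all dimensions}, Adv. Math. 458 (2024).

\bibitem[KX1]{KX1} D. Kazaras and K. Xu, \emph{Drawstrings and flexibility in the Geroch conjecture}, arXiv:2309.03756.

\bibitem[KX2]{KX2} D. Kazaras and K. Xu, \emph{Codimension 2 drawstrings with scalar curvature lower bounds}, arXiv:2501.09149.

\bibitem[LM]{LM} H. B. Lawson and M.-L. Michelsohn, \emph{Spin Geometry}, Princeton University Press, 1989.

\bibitem[Led]{Led} M. Ledoux, \emph{A simple analytic proof of an inequality by P. Buser}, Proc. Amer. Math. Soc. 121 (1994).

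\bibitem[Lee]{Lee} M.-C. Lee, \emph{Quantification of scalar curvature under $C^0$ convergence using smoothing}, arXiv:2604.17759.

\bibitem[LNN]{LNN} M.-C. Lee, A. Naber and R. Neumayer, \emph{$d_p$-convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023).

\bibitem[Lott]{Lott} J. Lott, \emph{Collapsing and Dirac-type operators}, Geom. Dedicata 91 (2002).

\bibitem[MY1]{MY1} L. Mazurowski and X. Yao, \emph{Scalar curvature under weak limits of manifolds}, arXiv:2605.03136.

\bibitem[MY2]{MY2} L. Mazurowski and X. Yao, \emph{Scalar curvature lower bounds and convergence in measure}, arXiv:2609.34141.

\bibitem[Miao]{Miao} P. Miao, \emph{Nonexistence of NNSC fill-ins with large mean curvature}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem[Pal]{Pal} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem[WZ]{WZ} G. Wang and Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

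\bibitem[Wit]{Wit} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982).

\end{thebibliography}

\end{document}
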